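\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
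\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Tits alternative for residually finite $PD_3$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every residually finite Poincar\'e duality group of dimension three satisfies the Tits alternative: each of its finitely generated subgroups is virtually solvable or contains a non-abelian free group. This was previously known under a coherence hypothesis. We first show that a finitely generated subgroup of any $PD_3$-group has an infinite linear quotient as soon as its profinite completion is infinite. The quotient comes from Ribet's lemma, applied to a family of representations congruent to the trivial one. We then use Novikov homology to treat the subgroups which virtually map onto $\Z$.
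\end{abstract}

\maketitle

\section{Introduction}

A Poincar\'e duality group of dimension three, or $PD_3$-group, is a group with the homological properties of the fundamental group of a closed aspherical $3$-manifold. The question of whether all such groups come from manifolds goes back to Wall. It has led to a long effort to deduce known properties of $3$-manifold groups from duality alone, see the surveys \cite{Wall} and \cite{HillmanQ}. One of the basic properties for which this remains open is the \emph{Tits alternative}, which asserts that every finitely generated subgroup is virtually solvable or contains a non-abelian free group. For $3$-manifold groups it follows from geometrization, and many cases were proved without geometrization in \cite{EvansJaco}, \cite{Parry}, \cite{ShalenWagreich} and \cite{KZ}.

For $PD_3$-groups the problem has been studied by Hillman \cite{HillmanT} and by Boileau and Boyer \cite{BB}. They assume that the group is \emph{almost coherent}, i.e., that all its finitely generated subgroups are of type $FP_2$. Under this assumption Boileau and Boyer prove the alternative, unless there is a subgroup of finite index all of whose finitely generated proper subgroups are cyclic. In particular they prove it for almost coherent groups with infinite profinite completion (\cite{BB}, Theorem 1.2 and Corollary 1.3). Coherence enters through the algebraic core theorem of Kapovich and Kleiner \cite{KK}, and the wish to remove it is expressed in the introduction of \cite{BB}. It is not known to hold even for residually finite $PD_3$-groups.

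A method of quite different origin produces representations of a group out of congruences. In \cite{Ribet} Ribet starts with an irreducible representation whose reduction is reducible, and finds a lattice for which the reduction does not split. In characteristic zero such a reduction must have infinite image. The irreducible representation can sometimes be supplied by a lower bound on the dimension of a deformation space, as in \cite{CullerShalen} for $3$-manifolds and in \cite{KW} for Galois groups.

In this paper we use this method in place of coherence. We show that a pro-$p$ group with an Artin presentation on sufficiently many generators has a linear representation with infinite image (Theorem \ref{thm:rep}). To do so we perturb the relations until they acquire an irreducible solution congruent to the trivial one, and then return to the original relations by means of Krull's height theorem and Ribet's lemma. Artin presentations are a feature of closed manifolds. Nevertheless we find them for the pro-$p$ completions of every finitely generated subgroup of an orientable $PD_3$-group with finite abelianization, whatever its index. It follows that a finitely generated subgroup of a $PD_3$-group has an infinite linear quotient if its profinite completion is infinite (Theorem \ref{thm:linear}). This is our first main result.

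By the theorem of Tits we are then left with subgroups which virtually map onto $\Z$. For subgroups of finite index we combine duality with Novikov homology. This gives our second main result: a $PD_3$-group with infinite profinite completion is virtually solvable or contains a non-abelian free group (Theorem \ref{thm:closed}). Subgroups of infinite index need a further argument, as they are not known to be of type $FP_2$. We prove that the residually finite ones without free subgroups are locally indicable, and deduce the missing finiteness from this. We arrive at our third main result: \emph{every residually finite $PD_3$-group satisfies the Tits alternative} (Theorem \ref{thm:main} and Corollary \ref{cor:rf}).

We do not prove the alternative for all $PD_3$-groups. What we show in general is that any counterexample must contain a non-trivial finitely generated group with no proper subgroup of finite index. The theorem of \cite{BB} allows some groups of that kind, so neither theorem contains the other. For another recent result on residually finite $PD_3$-groups, the failure of property (T), we refer to Rudd \cite{Rudd}.

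\section{Background and notation}

Following Hillman we call a group \emph{restrained} if it has no non-abelian free subgroup. A group is \emph{linear} if it embeds in $\GL_n$ of some field, and \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. Our reference for homology and finiteness conditions is \cite{Brown}. For $B$ of type $FP$ we write $\chi(B)=\sum(-1)^i\dim H_i(B;\Q)$. One has $\chi(B')=[B:B']\chi(B)$ if $B'$ has finite index in $B$ (\cite{Brown}, IX.6).

A \emph{$PD_3$-group} is a group $\Gamma$ of type $FP$ such that $H^i(\Gamma;\Z\Gamma)$ is zero for $i\neq3$ and infinite cyclic for $i=3$. We do not assume finite presentability. Such a group is torsion-free and has one end. Its subgroups of finite index are $PD_3$-groups, and one of index at most $2$ is \emph{orientable}. For orientable $\Gamma$, cap product with a fundamental class $z\in H_3(\Gamma;\Z)$ gives isomorphisms
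\begin{equation}\label{eq:PD}
H^i(\Gamma;M)\cong H_{3-i}(\Gamma;M),
\end{equation}
natural in the module $M$ (\cite{Brown}, VIII.10). Subgroups of infinite index have cohomological dimension at most $2$ by \cite{Strebel}. So if $B$ is such a subgroup and has $l$ generators, there is a projective resolution
\begin{equation}\label{eq:res}
0\to\mR_B\to(\Z B)^l\to\Z B\to\Z\to0,
\end{equation}
and $B$ is of type $FP$ exactly when $\mR_B$ is finitely generated.

\begin{theorem}[\cite{Tits}]\label{thm:tits}
A finitely generated restrained linear group is virtually solvable.
\end{theorem}

\begin{theorem}[\cite{Guralnick}, \cite{Lucchini}, \cite{MannSegal}]\label{thm:rank}
Let $B$ be finitely generated. Suppose there is a constant $c$ such that $\dim H^1(B_1;\F_p)\leq c$ for all primes $p$ and all subgroups $B_1$ of finite index. Then the image of $B$ in its profinite completion is virtually solvable.
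\end{theorem}

Indeed, the hypothesis implies that every $p$-subgroup of a finite quotient of $B$ is generated by $c$ elements. By \cite{Guralnick} and \cite{Lucchini} every subgroup of a finite quotient is then generated by $c+1$ elements. By \cite{MannSegal} a finitely generated residually finite group with this property is virtually solvable. We will use both theorems together with the fact that an infinite finitely generated virtually solvable group has a subgroup of finite index which maps onto $\Z$.

Let $\varphi:B\to\Z$ be a non-zero homomorphism. We say that $\varphi$ is \emph{ascending with base $A$} if $A$ is a finitely generated subgroup and there is $u\in B$ such that $\varphi(u)$ generates $\varphi(B)$, $A\subset uAu^{-1}$ and $\ker\varphi=\bigcup_ju^jAu^{-j}$. Then $B$ is an ascending HNN extension of $A$, and we have the Mayer--Vietoris sequence
\begin{equation}\label{eq:MV}
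H^{i-1}(A;M)\to H^i(B;M)\to H^i(A;M)\xrightarrow{1-\theta}H^i(A;M),
\end{equation}
where $\theta$ is induced by $a\mapsto u^{-1}au$ on $A$ and by the action of $u$ on $M$.

If $\mA$ is a ring containing $\Z B$, we let $B$ act on it by $b\cdot x=xb^{-1}$. Thus $H_i(B;\mA)=\Tor_i^{\Z B}(\mA,\Z)$, and homology and cohomology are left $\mA$-modules. The \emph{Novikov ring} $\Nov_\varphi$ consists of the formal sums $\sum_{b\in B}n_bb$, $n_b\in\Z$, which for every $j$ have only finitely many non-zero terms with $\varphi(b)\leq j$. One always has $H_0(B;\Nov_\varphi)=0$.

\begin{theorem}[\cite{BNS}, \cite{Sikorav}, see also \cite{Kielak}]\label{thm:sikorav}
Let $B$ be finitely generated and let $\varphi:B\to\Z$ be non-zero. If $\varphi$ is ascending, then at least one of the groups $H_1(B;\Nov_{\pm\varphi})$ vanishes. If both vanish, then $\ker\varphi$ is finitely generated.
\end{theorem}

\begin{theorem}[\cite{HK}, \cite{EM}, \cite{EL}]\label{thm:fibre}
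If a homomorphism from a $PD_3$-group onto $\Z$ has finitely generated kernel, then this kernel is the fundamental group of a closed aspherical surface.
\end{theorem}

\begin{theorem}[\cite{JZLA}]\label{thm:field}
If $H$ is locally indicable, then $\Z H$ embeds in a division ring.
\end{theorem}

\section{Congruences with the trivial representation}\label{sec:cong}

Fix a prime $p$. Let $F$ be the free pro-$p$ group on $x_1,\dots,x_d$ and let $\Phi(F)$ be its Frattini subgroup. The following is a pro-$p$ form of the presentations which Gonz\'alez-Acu\~na \cite{GA} attached to closed $3$-manifolds.

\begin{definition}
An \emph{Artin presentation of rank $d$} of a pro-$p$ group $G$ is an isomorphism $G\cong F/N$, where $N$ is the closed normal subgroup generated by elements $r_1,\dots,r_d\in\Phi(F)$ satisfying
\begin{equation}\label{eq:artin}
(r_1x_1r_1^{-1})\cdots(r_dx_dr_d^{-1})=x_1\cdots x_d .
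\end{equation}
\end{definition}

For the rest of this section we fix such a presentation and work under the following assumption.

\begin{assumption}\label{ass}
If $p$ is odd, then $n=2$ and $d\geq3$. If $p=2$, then $n=3$ and $d\geq28$.
\end{assumption}

Put $m=n^2-1$. In both cases $p\nmid n$ and $d\geq m(m-1)/2$. For $n\times n$ matrices we write $[a,b]=ab-ba$ and $a^0=a-\tr(a)/n$. Let $k=\ov{\F}_p$ and $V=\fsl_n(k)$. The trace form on $V$ is non-degenerate and $[V,V]=V$. A tensor in $V\otimes V$ is called symmetric if it is fixed by the interchange of the factors.

\subsection{Leading terms}
Given $Y=(Y_1,\dots,Y_d)\in V^d$ and $I\subset\{1,\dots,d\}$ we put $Y_I=\sum_{i\in I}Y_i$. For $e\in\{1,2\}$ we let $v(I,e)\in V^d$ have $i$-th entry $(Y_I^e)^0$ for $i\in I$ and $0$ for $i\notin I$.

\begin{lemma}\label{lem:span}
Suppose that $Y_1,\dots,Y_d$ span $V$, and let $\gamma\in V^d$.
\begin{enumerate}
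\item[(i)] If $\sum Y_i\otimes\gamma_i$ is symmetric, then $\gamma$ is a linear combination of the $v(I,1)$.
\item[(ii)] If $\sum[Y_i,\gamma_i]=0$, then $\gamma$ is a linear combination of the $v(I,1)$ and the $v(I,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Regard $Y$ and $\gamma$ as $m\times d$ matrices, so that $Y\gamma^T=\gamma Y^T$. Let $Y'$ be a right inverse of $Y$. Then $L=Y'\gamma+\gamma^TY'^T-Y'\gamma Y^TY'^T$ is symmetric and $YL=\gamma$. The symmetric $d\times d$ matrices are spanned by the matrices $1_I1_I^T$, where $1_I$ is the indicator vector of $I$, and $Y1_I1_I^T=v(I,1)$.

(ii) Let $(\xi_i)\in V^d$ be orthogonal to all the $v(I,e)$ for the trace form. It is enough to find $Z\in V$ with $\xi_i=[Z,Y_i]$ for all $i$, since then $\sum\tr(\xi_i\gamma_i)=\tr(Z\sum[Y_i,\gamma_i])=0$.

Orthogonality to the $v(I,1)$ gives $\tr(\xi_iY_j)=-\tr(\xi_jY_i)$ for all $i,j$. Hence every linear relation among the $Y_i$ also holds among the $\xi_i$. So $\xi_i=\xi(Y_i)$ for an endomorphism $\xi$ of $V$ which is skew for the trace form. If $n=2$, the skew endomorphisms form a space of dimension $3$, which therefore equals $\ad V$.

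Now let $n=3$ and $p=2$. We have $\tr(\xi(Y_I)Y_I^2)=0$ for every $I$. Sum this over the subsets $I$ of a three-element set $\{i,j,l\}$. In characteristic $2$ the result says that the alternating trilinear form
\[
\tr(\xi(a)[b,c])+\tr(\xi(b)[c,a])+\tr(\xi(c)[a,b])=\tr\big(([\xi a,b]+[a,\xi b]-\xi[a,b])\,c\big)
\]
vanishes at $(Y_i,Y_j,Y_l)$. So it vanishes identically, and $\xi$ is a derivation.

It remains to check that skew derivations of $V$ are inner. They form a representation of the diagonal torus, so we may assume that $\xi$ has a weight $\mu$. For diagonal $h\in V$ we have $\mu(h)\xi=[\ad h,\xi]=-\ad\xi(h)$. Thus $\xi$ is inner unless $\mu(h)=0$ for all such $h$, which means that $\mu$ lies in twice the root lattice. As $\mu$ is a difference of two weights of $V$, this leaves $\mu=2\alpha$ with $\alpha$ a root, and $\mu=0$. In the first case $\xi$ kills every weight space other than $V_{-\alpha}$. That space is the bracket of two other root spaces, so $\xi=0$. In the second case $\xi$ scales each matrix unit $e_{ij}$, $i\neq j$. After subtracting some $\ad h$ we may assume that it kills $e_{12}$ and $e_{23}$. Being skew, it then kills $e_{21}$ and $e_{32}$. These four elements generate $V$, so again $\xi=0$.
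\end{proof}

Substitute $x_i=1+X_i$ and expand $r_i$ as a power series in non-commuting variables. Since $r_i\in\Phi(F)$, we have $r_i\equiv1+c_i(X)$ modulo $p$ and terms of degree at least $3$, where $c_i$ is homogeneous of degree $2$. The cubic terms of \eqref{eq:artin} give $\sum[X_i,c_i(X)]=0$ over $\F_p$.

\begin{lemma}\label{lem:Y}
There is $Y\in V^d$ such that $Y_1,\dots,Y_d$ span $V$ and $\sum Y_i\otimes c_i(Y)^0$ is symmetric.
\end{lemma}

\begin{proof}
The quotient of $V\otimes V$ by the symmetric tensors has dimension $m(m-1)/2$, and the bracket maps it onto $V$. For every $Y$ the class of $\sum Y_i\otimes c_i(Y)^0$ lies in the kernel. So the symmetry condition consists of $m(m-3)/2$ homogeneous equations, and defines a non-empty closed subset of $V^d$ of codimension at most $m(m-3)/2$. The tuples which do not span $V$ form a closed subset of codimension $d-m+1$, which is larger.
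\end{proof}

We fix such a $Y$, and a set $J$ of $m$ indices such that $(Y_j)_{j\in J}$ is a basis of $V$.

\subsection{Perturbing the relations}
Let $W$ be the ring of Witt vectors of $k$. From now on $X_1,\dots,X_d$ are generic $n\times n$ matrices of trace zero, and $S$ is the polynomial ring over $W$ in their $md$ independent entries. Let $C\subset S$ be the graded ring of invariants for simultaneous conjugation by the group scheme $\GL_n$, and let $C_+$ be its ideal of positive degree. Let $T\subset\Mat_n(S)$ be the $C$-algebra generated by the $X_i$. It consists of covariants, and $\tr T\subset C$. By Seshadri's theorems \cite{Seshadri}, $C$ is a finitely generated $W$-algebra, the covariants (and hence $T$) form a finite $C$-module, and $\Spec S\to\Spec C$ is surjective.

Let $t$ be a variable and let $R$ be the completion of $C[t]$ at the maximal ideal $(p,t,C_+)$. It is a subring of the ring of power series over $W$ in $t$ and the entries of the $X_i$. So it is a complete Noetherian local domain, and we write $\fm$ for its maximal ideal. Generic orbits are closed and have dimension $m$, so $C$ has transcendence degree $m(d-1)$ over $W$ and
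\begin{equation}\label{eq:dim}
\dim R=m(d-1)+2 .
\end{equation}
Put $E=T\otimes_CR$. This is a finite $R$-algebra of matrices of power series, with $\tr E\subset R$. Let $E_+$ be the ideal of elements vanishing at $X=0$. Setting $x_i=1+X_i$ defines a homomorphism $F\to1+E_+$ which is continuous for the $\fm$-adic topology. We denote elements of $F$ and their images by the same letters. Finally, let $\sigma$ be the specialization, with values in $k[[s]]$ or in $\Mat_n(k[[s]])$, which reduces coefficients modulo $p$ and sends
\[
X_i\mapsto sY_i,\qquad t\mapsto s .
\]

Call $g=(g_1,\dots,g_d)\in(1+E_+)^d$ \emph{admissible} if the elements $y_i=g_ix_ig_i^{-1}$ satisfy $y_1\cdots y_d=x_1\cdots x_d$. The tuple $r$ is admissible. We modify it by formal versions of the twist flows of \cite{Goldman}, which play the role of the holonomy perturbations of \cite{Floer}.

\begin{prop}\label{prop:family}
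There is an admissible $g$ with $g_i\equiv r_i\pmod{tE}$ and $\sigma(g_i^0)=0$ for all $i$.
\end{prop}

\begin{proof}
Let $g$ be admissible and let $I\subset\{1,\dots,d\}$. With all products taken in increasing order, put
\[
w_i=\prod_{j<i,\ j\notin I}y_j,\qquad y_I=\prod_{i\in I}w_iy_iw_i^{-1},\qquad\text{so that}\qquad y_1\cdots y_d=y_I\prod_{j\notin I}y_j .
\]
Let $\tau=1+at^b(y_I-1)^e$ with $a\in W$, $b\geq1$ and $e\in\{1,2\}$. Replace $g_i$ by $w_i^{-1}\tau w_ig_i$ for $i\in I$, and leave the other $g_i$ alone. This does not change the $w_i$, and it replaces $y_I$ by $\tau y_I\tau^{-1}=y_I$. So the new tuple is admissible. We call this operation a twist.

Suppose now that $\nu\geq2$ and $\sigma(g_i^0)\equiv s^\nu\gamma_i\pmod{s^{\nu+1}}$ for all $i$, with $\gamma\in V^d$. Then
\[
\sigma(y_i)\equiv\sigma(x_i)+s^{\nu+1}[\gamma_i,Y_i]\pmod{s^{\nu+2}},
\]
and admissibility gives $\sum[Y_i,\gamma_i]=0$. If $b+e=\nu$, then $\sigma(w_i^{-1}\tau w_i)\equiv1+\ov as^\nu Y_I^e\pmod{s^{\nu+1}}$, where $\ov a\in k$ is the residue of $a$. So the corresponding twist replaces $\gamma$ by $\gamma+\ov a\,v(I,e)$.

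We start with $g=r$ and $\nu=2$, where $\gamma_i=c_i(Y)^0$. By the choice of $Y$ and Lemma \ref{lem:span}(i), finitely many twists with $b=e=1$ make $\gamma$ zero. For each $\nu\geq3$ in turn, Lemma \ref{lem:span}(ii) allows us to make $\gamma$ zero by finitely many twists with $b=\nu-e\geq\nu-2$. The resulting tuples converge $t$-adically, and the limit has the required properties.
\end{proof}

Fix $g$ as in Proposition \ref{prop:family}. Let $\fa\subset R$ be the ideal generated by all the elements $\tr(g_i^0X_j)$, and put $\delta=\det(\tr X_iX_j)_{i,j\in J}\in R$.

\begin{prop}\label{prop:height}
There is a prime ideal $\fq\supset\fa$ of $R$ such that $t\delta\notin\fq$ and $\dim R/\fq\geq2$.
\end{prop}

\begin{proof}
Let $\fp$ be the kernel of $\sigma:R\to k[[s]]$. It contains $\fa$ and does not contain $t\delta$. We claim that $\fa R_\fp$ is generated by $m(d-1)$ elements. Granting this, let $\fq\subset\fp$ be a minimal prime over $\fa$. Its height is at most $m(d-1)$ by Krull's theorem. Since $R$ is a complete local domain, \eqref{eq:dim} gives $\dim R/\fq\geq2$.

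To prove the claim let $\mL$ be the module of elements of trace zero in $E_\fp$. As $\delta$ is a unit in $R_\fp$, Cramer's rule shows that $\mL$ is free with basis $(X_j)_{j\in J}$. Write $g_i=\lambda_i(1+v_i)$ with $\lambda_i=\tr(g_i)/n\in R^\times$ and $v_i\in\mL$. Then $\fa R_\fp$ is generated by the coordinates of $v=(v_i)$ in any basis of $\mL^d$. Modulo $\fa^2E_\fp$ we have $y_i\equiv x_i+[v_i,x_i]$. Put $P_i=x_1\cdots x_i$ and $P_0=1$. Expanding the identity $y_1\cdots y_dP_d^{-1}=1$ we get $\beta(v)\in\fa^2\mL$, where $\beta:\mL^d\to\mL$ is the linear map
\[
\beta(u_1,\dots,u_d)=\sum_i\big(P_{i-1}u_iP_{i-1}^{-1}-P_iu_iP_i^{-1}\big).
\]

The map $\beta$ is surjective. By Nakayama's lemma we may check this after base change along $\sigma:R_\fp\to k((s))$, which turns $\mL$ into $\fsl_n(k((s)))$. If $\xi$ is orthogonal to the image, then $\sigma(P_{i-1})^{-1}\xi\sigma(P_{i-1})=\sigma(P_i)^{-1}\xi\sigma(P_i)$ for all $i$. Hence $\xi$ commutes with all the $\sigma(P_i)$, and so with all the $Y_i$. Thus $\xi$ is a scalar of trace zero, i.e., $\xi=0$.

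We can therefore choose a basis of $\mL^d$ in which $\beta$ is the projection to the first $m$ coordinates. These coordinates of $v$ lie in $\fa^2R_\fp$. By Nakayama's lemma the other $m(d-1)$ generate $\fa R_\fp$.
\end{proof}

\subsection{Choice of a lattice}
We need the following form of Ribet's lemma (cf. \cite{Ribet}, Proposition 2.1, and \cite{Bellaiche}).

\begin{lemma}\label{lem:ribet}
Let $\Oo$ be a discrete valuation ring with uniformizer $\varpi$ and fraction field $K$. Let $\Lambda\subset\Mat_n(K)$ be an $\Oo$-subalgebra which is finite over $\Oo$ and spans $\Mat_n(K)$. Then there is a $\Lambda$-stable lattice $\mM\subset K^n$ such that the $\Lambda$-module $\mM/\varpi\mM$ is indecomposable.
\end{lemma}

\begin{proof}
Choose a stable lattice $\mM_0$ and a maximal proper $\Lambda$-submodule $\mM_1\supset\varpi\mM_0$ of it. For some $c$ we have $\varpi^c\End_\Oo(\mM_0)\subset\Lambda$. A submodule of $\mM_0$ which is not contained in $\mM_1$ contains a primitive vector, and hence contains $\varpi^c\mM_0$. So there is a minimal such submodule $\mM$, and it is a lattice. All its proper submodules lie in $\mM\cap\mM_1\neq\mM$. Thus $\mM/\varpi\mM$ is not a sum of two proper submodules.
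\end{proof}

\begin{theorem}\label{thm:rep}
Let $G$ be a pro-$p$ group with an Artin presentation of rank $d$, and let Assumption \ref{ass} hold. Then there are a field $\kappa$ and a homomorphism $\rho:G\to\PGL_n(\kappa)$ under which every dense subgroup of $G$ has infinite image.
\end{theorem}

\begin{proof}
Let $\fq$ be as in Proposition \ref{prop:height} and let $\fr$ be a minimal prime over $\fq+tR$. Then $\fr/\fq$ has height one, so $\fr\neq\fm$.

Since $\Spec S\to\Spec C$ is surjective and of finite type, there is a finite extension $K$ of the fraction field of $R/\fq$ such that $C\to K$ extends to $S$. This gives a homomorphism of $R$-algebras $\pi:E=T\otimes_CR\to\Mat_n(K)$ which commutes with the trace. As $\delta\notin\fq$, the matrices $\pi(X_j)$, $j\in J$, form a basis of $\fsl_n(K)$. As $\fa\subset\fq$, it follows that each $\pi(g_i)$ is scalar.

Choose a discrete valuation ring $\Oo$ of $K$ which dominates $(R/\fq)_\fr$. After enlarging $K$ and $\Oo$ we may assume that the residue field $\kappa$ is algebraically closed. Lemma \ref{lem:ribet} applies to $\Lambda=\Oo\,\pi(E)$. Reducing the resulting lattice we get a homomorphism
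\[
\ov\pi:E\to\Mat_n(\kappa)
\]
for which $\kappa^n$ is indecomposable under the $\ov\pi(x_i)$. The restriction of $\ov\pi$ to $R$ has kernel $\fr$, and on $C$ it is evaluation at the tuple $(\ov\pi(X_i))$. Since $t\in\fr$, the matrices $\ov\pi(r_i)=\ov\pi(g_i)$ are scalar.

The kernel of $F\to\PGL_n(\kappa)$ is $\{w\in F: w^0\in\ker\ov\pi\}$. It is closed, because every submodule of the finite $R$-module $E$ is closed. So it contains $N$, and we get $\rho:G\to\PGL_n(\kappa)$ with closed kernel.

Suppose that a dense subgroup has finite image. Then $\ker\rho$ is open and $\rho(G)$ is a finite $p$-group. Since $p\nmid n$ it lifts to a $p$-group $P\subset\SL_n(\kappa)$, and each $\ov\pi(x_i)$ is a scalar multiple of an element of $P$. The field $\kappa$ is a $W$-algebra, so its characteristic is $0$ or $p$. In characteristic $0$ the indecomposable representation $\kappa^n$ of $P$ is irreducible. Then $n$ divides the order of $P$, which is absurd. In characteristic $p$ we may take $P$ to be upper triangular and unipotent. Since $\tr\ov\pi(x_i)=n$, the $\ov\pi(X_i)$ are then strictly upper triangular. Every invariant of positive degree vanishes at such a tuple. So $\fr$ contains $p$, $t$ and $C_+$, contradicting $\fr\neq\fm$.
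\end{proof}

\section{Linear quotients}\label{sec:linear}

In this section we show that Theorem \ref{thm:rep} can be applied to subgroups of $PD_3$-groups. Until Theorem \ref{thm:linear}, $\Gamma$ is an orientable $PD_3$-group with a fixed finite generating set and $B$ is a finitely generated subgroup.

\subsection{Definitions}
Put $\Omega=B\backslash\Gamma$. The quotient $X_B$ of the Cayley graph of $\Gamma$ by $B$ is a connected locally finite graph with vertex set $\Omega$. For a $B$-module $M$ let $\Coind M$ be the module of $B$-equivariant functions $\Gamma\to M$, with $\Gamma$ acting by right translation. Let $\Ind M$ be the submodule of functions supported on finitely many cosets. Shapiro's lemma and \eqref{eq:PD} identify $H^i(\Gamma;\Coind M)$ with $H^i(B;M)$ and $H^i(\Gamma;\Ind M)$ with $H_{3-i}(B;M)$. So we have an exact sequence, natural in $M$,
\begin{equation}\label{eq:ends}
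H_3(B;M)\to H^0(B;M)\to(\Coind M/\Ind M)^\Gamma\to H_2(B;M)\to H^1(B;M).
\end{equation}

\begin{definition}\label{def:fs}
A homomorphism $f$ from $B$ to a group $Q$ is \emph{finitely supported} if there is a map $h:\Gamma\to Q$ such that $h(b\gamma)=f(b)h(\gamma)$ for all $b\in B$ and $\gamma\in\Gamma$, and such that for every $\gamma\in\Gamma$ the element
\[
c(B\gamma_0,\gamma)=h(\gamma_0)^{-1}h(\gamma_0\gamma)
\]
is trivial for all but finitely many cosets $B\gamma_0\in\Omega$.
\end{definition}

We have $c(\omega,\gamma\gamma')=c(\omega,\gamma)c(\omega\gamma,\gamma')$, so it is enough to check the condition for generators $\gamma$. If $B$ has finite index, every homomorphism is finitely supported. A homomorphism $B\to\Z$ in the image of the last map of \eqref{eq:ends} is also finitely supported. Indeed, it comes from a cocycle $\gamma\mapsto c(\,\cdot\,,\gamma)$ with values in $\Ind\Z$, and we may take $h(\gamma)=c(B,\gamma)$.

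\subsection{Ends}

\begin{lemma}\label{lem:inj}
Suppose that $B\neq1$ and that no non-trivial element of $B$ fixes a non-zero element of $M$. Then $H_2(B;M)\to H^1(B;M)$ is injective.
\end{lemma}

\begin{proof}
Let $f\in\Coind M$ be $\Gamma$-invariant modulo $\Ind M$. By \eqref{eq:ends} it is enough to show that $f\in\Ind M$. We can delete finitely many edges of $X_B$ in such a way that $f$ is constant on each component of the preimage of what remains in the Cayley graph. What remains has finitely many components. Let $U$ be an infinite one and let $\tilde U$ be a component of its preimage. If the stabilizer of $\tilde U$ in $B$ were trivial, then $\tilde U$ would map isomorphically to $U$, and only finitely many edges would leave it. Both $\tilde U$ and its complement, which contains a translate of $\tilde U$, would be infinite. This is impossible as $\Gamma$ has one end. So the stabilizer is non-trivial. It fixes the value of $f$ on $\tilde U$, which is therefore zero.
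\end{proof}

The next proposition says that a subgroup with finite abelianization looks like the group of a closed manifold as far as its finite covers are concerned.

\begin{prop}\label{prop:ends}
Suppose that $B$ has infinite index in $\Gamma$ and finite abelianization.
\begin{enumerate}
\item[(i)] If $B_1$ has finite index in $B$, every homomorphism from $B_1$ to a finite group is finitely supported.
\item[(ii)] If $B'$ is normal of finite index in $B$, every homomorphism $B'\to\Z$ has a positive multiple which is finitely supported.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B'$ be normal of finite index and put $Q=B/B'$. Let $\mE$ be the space of ends of $X_{B'}$. It is a non-empty profinite set with an action of $Q$. Write $C(\mE,\Z)$ for the module of locally constant functions on it. For $B'$ and $M=\Z$ the sequence \eqref{eq:ends} is the exact sequence of $Q$-modules
\begin{equation}\label{eq:ends2}
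0\to\Z\to C(\mE,\Z)\to H_2(B';\Z)\to H^1(B';\Z).
\end{equation}
Let $L$ be the cokernel of the last map, tensored with $\Q$. By \eqref{eq:res} the homology of $B'$ is that of a complex
\begin{equation}\label{eq:cx}
P\to(\Z Q)^l\to\Z Q,
\end{equation}
where $P=\Z Q\otimes_{\Z B}\mR_B$ is projective. The composite map $C(\mE,\Z)\to H_2(B';\Z)\subset P$ has kernel $\Z$ and finitely generated cokernel. Hence the Tate cohomology groups of $C(\mE,\Z)$ for any subgroup of $Q$ are finite.

Let $Q_0\subset Q$ have prime order $\ell$. Restriction to the fixed points maps $\hat H^0(Q_0;C(\mE,\Z))$ onto $C(\mE^{Q_0},\F_\ell)$. So $\mE^{Q_0}$ is finite. We can therefore choose a non-empty finite $Q$-stable set $\Sigma\subset\mE$ outside of which $Q$ acts freely. Let $C_\Sigma\subset C(\mE,\Z)$ consist of the functions vanishing on $\Sigma$. It is the directed union of the modules $C(U,\Z)$, where $U$ runs over the $Q$-stable compact open subsets of $\mE\setminus\Sigma$. Each $U$ has a compact open fundamental domain, so these modules are induced and $C_\Sigma$ is cohomologically trivial.

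As $\Sigma$ is non-empty, $C_\Sigma$ embeds in $P$. The quotient $P/C_\Sigma$ is finitely generated and cohomologically trivial. So it has a resolution of length one by finitely generated projective $\Z Q$-modules (\cite{Brown}, VI.8). By Swan's theorem \cite{Swan} such projective modules become free over $\Q Q$. Thus the class of $(P/C_\Sigma)\otimes\Q$ in the rational representation ring of $Q$ is a multiple of $[\Q Q]$. Rational representations of $Q$ are self-dual, so \eqref{eq:ends2} and \eqref{eq:cx} show that this class equals $[\Q\Sigma]-[L]+(l-1)[\Q Q]$. Hence
\[
[\Q\Sigma]-[L]=a[\Q Q]\qquad\text{for some }a\in\Z .
\]
Now $H^1(B';\Q)^Q=H^1(B;\Q)=0$, so $L^Q=0$. Comparing invariants we see that $a$ is the number of orbits in $\Sigma$. Comparing dimensions we get $\dim L=|\Sigma|-a|Q|\leq0$. It follows that $L=0$, which proves (ii), and that $Q$ acts freely on all of $\mE$.

For (i) let $f$ be a homomorphism from $B_1$ to a finite group, and take $B'\subset\ker f$. Choose a compact open fundamental domain for $B_1/B'$ in $\mE$. It is the set of ends of a set $U$ of vertices of $X_{B'}$ which only finitely many edges leave. The translates of $U$ under $B_1/B'$ have finite pairwise intersections and cover all but finitely many vertices. After changing $U$ by a finite set we may assume that they partition the vertices. The map given by $h(\gamma)=f(b)$ for $B'\gamma\in bU$ then satisfies Definition \ref{def:fs}.
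\end{proof}

\subsection{Pro-$p$ completions}

\begin{lemma}\label{lem:class}
Let $f:B\to Q$ be a finitely supported homomorphism such that $f^*:H^1(Q;\F_p)\to H^1(B;\F_p)$ is surjective. Then there is $z_Q\in H_3(Q;\Z)$ with the following property. For every $a\in H^2(Q;\F_p)$ with $f^*a\neq0$ there is $\eta\in H^1(Q;\F_p)$ with $\langle a\cup\eta,z_Q\rangle\neq0$.
\end{lemma}

\begin{proof}
We use normalized bar complexes. With $c$ as in Definition \ref{def:fs} and $\omega\in\Omega$ put
\[
c_\omega[\gamma_1|\cdots|\gamma_j]=[c(\omega,\gamma_1)\,|\,c(\omega\gamma_1,\gamma_2)\,|\cdots|\,c(\omega\gamma_1\cdots\gamma_{j-1},\gamma_j)] .
\]
For $j\geq1$ this is zero for all but finitely many $\omega$. The sum $\sum_\omega c_\omega$ commutes with the boundary maps between positive degrees. We let $z_Q$ be the image of the fundamental class $z$ under it.

A normalized cocycle $a$ of positive degree on $Q$ gives a cocycle $\tilde a$ on $\Gamma$ with values in $\Ind\F_p$, whose component at $\omega$ is $a\circ c_\omega$. The image of $\tilde a$ in $H^*(\Gamma;\Coind\F_p)=H^*(B;\F_p)$ is $f^*a$. From the definitions,
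\[
\langle a\cup\eta,z_Q\rangle=\langle\tilde a\cup\tilde\eta,z\rangle,
\]
where on the right we pair functions on $\Omega$ by summing their product. If $a$ has degree $2$ and $f^*a\neq0$, then $\tilde a\cap z$ is a non-zero element of $H_1(\Gamma;\Ind\F_p)$ by \eqref{eq:PD}. The dual of this space is $H^1(\Gamma;\Coind\F_p)=H^1(B;\F_p)$, and all its elements come from classes $\tilde\eta$.
\end{proof}

That classes in $H_3$ govern the nilpotent quotients of $3$-manifold groups is known from \cite{Turaev} and \cite{CGO}. We need the following version of this principle.

\begin{prop}\label{prop:artin}
Suppose that every homomorphism from $B$ to a finite $p$-group is finitely supported. Then the pro-$p$ completion $G$ of $B$ has an Artin presentation of rank $d=\dim H^1(B;\F_p)$.
\end{prop}

\begin{proof}
In this proof $[a,b]=aba^{-1}b^{-1}$ and all subgroups of $F$ are closed. Write $G=F/N$ with $F$ free on $x_1,\dots,x_d$ and $N\subset\Phi(F)$. Let $\eta_1,\dots,\eta_d:F\to\F_p$ be dual to the $x_i$. Put
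\[
N_0=N,\qquad M_j=[N_j,F],\qquad N_{j+1}=N_j^pM_j .
\]
The $N_j$ have trivial intersection, and $N_{j+1}$ is central modulo $M_{j+1}$. So the commutator induces a bilinear map
\begin{equation}\label{eq:bil}
N_j/N_{j+1}\times F/\Phi(F)\to M_j/M_{j+1}.
\end{equation}
In particular $[N,N]\subset M_1$, and every element of $M_j/M_{j+1}$ has the form $\prod_i[n_i,x_i]$ with $n_i\in N_j$.

Let $U\subset\Phi(F)$ be open and normal in $F$. We claim that there is $r\in N^d$ such that
\begin{equation}\label{eq:approx}
\prod_i[r_i,x_i]\in M_1U\quad\text{and the $r_i$ generate }NU/N_1U .
\end{equation}
Put $Q=F/NU$ and let $z_Q$ be the class which Lemma \ref{lem:class} attaches to $B\to Q$. Let $A$ be the abelianization of $NU/U$, and let $\epsilon\in H^2(Q;A)$ be the class of the extension $F/[N,N]U$. Represent $\epsilon\cap z_Q\in H_1(Q;A)$ by a cycle $\sum_\nu[q_\nu]\otimes a_\nu$, and lift $q_\nu$ to $w_\nu\in F$ and $a_\nu$ to $n_\nu\in N$. The cycle condition $\sum(q_\nu^{-1}a_\nu-a_\nu)=0$ says that $\prod[w_\nu^{-1},n_\nu]\in[N,N]U$. Put
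\[
r_i=\prod_\nu n_\nu^{\eta_i(w_\nu)},
\]
with the exponents lifted to $\Z$. By \eqref{eq:bil} the first half of \eqref{eq:approx} holds.

For the second half let $\psi:NU/N_1U\to\F_p$ kill all the $r_i$. We have
\[
\psi(r_i)=\sum_\nu\eta_i(q_\nu)\psi(a_\nu)=\pm\langle\psi_*\epsilon\cup\eta_i,z_Q\rangle .
\]
By Lemma \ref{lem:class} the pull-back of $\psi_*\epsilon$ to $B$ vanishes. Suppose that $\psi\neq0$. Then $\psi_*\epsilon$ is the class of a quotient $\tilde Q$ of $F$ which is a central extension of $Q$ by $\F_p$, and $N$ maps onto this $\F_p$. The map $B\to Q$ lifts to the $p$-group $\tilde Q$, and the lift extends to $G$. The composite $F\to G\to\tilde Q$ differs from the quotient map by a homomorphism $F\to\F_p$. Both the composite and this homomorphism kill $N$. Hence so does the quotient map, a contradiction. This proves the claim.

The tuples satisfying \eqref{eq:approx} form closed subsets of $N^d$ which decrease with $U$. By compactness there are $r_i$ which generate $N/N_1$ and satisfy $\prod[r_i,x_i]\in M_1$. Put
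\[
\Pi(r)=(r_1x_1r_1^{-1})\cdots(r_dx_dr_d^{-1})(x_1\cdots x_d)^{-1}.
\]
The $[r_i,x_i]$ are central modulo $M_1$, so $\Pi(r)\in M_1$. If $\Pi(r)\in M_j$ with $j\geq1$, write $\Pi(r)\equiv\prod[n_i,x_i]$ modulo $M_{j+1}$ with $n_i\in N_j$, and replace $r_i$ by $r_in_i^{-1}$. Modulo $M_{j+1}$ this multiplies $r_ix_ir_i^{-1}$ by the central element $[n_i,x_i]^{-1}$, so now $\Pi(r)\in M_{j+1}$. In the limit we obtain \eqref{eq:artin}. The $r_i$ have not changed modulo $N_1$, so they generate $N$ as a closed normal subgroup.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $B$ be a finitely generated subgroup of a $PD_3$-group. If the profinite completion of $B$ is infinite, then $B$ has an infinite linear quotient.
\end{theorem}

\begin{proof}
Suppose it has none. By induction of representations, no subgroup of finite index in $B$ has one. We may thus assume that $B$ lies in an orientable $PD_3$-group $\Gamma$. All subgroups of finite index in $B$ have finite abelianization.

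Let $B_1$ be such a subgroup. All its homomorphisms to finite groups are finitely supported. This is automatic if $B$ has finite index in $\Gamma$, and is Proposition \ref{prop:ends}(i) otherwise. Since $\PGL_n(\kappa)$ is linear, Proposition \ref{prop:artin} and Theorem \ref{thm:rep} give $\dim H^1(B_1;\F_p)\leq27$ for every $p$. By Theorem \ref{thm:rank} the group $B$ has an infinite virtually solvable quotient (a similar reduction occurs in \cite{BB}, Proposition 2.2). So a subgroup of finite index maps onto $\Z$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:virt}
If $B$ as in Theorem \ref{thm:linear} is restrained, then a normal subgroup of finite index in $B$ maps onto $\Z$.
\end{corollary}

\begin{proof}
Quotients of restrained groups are restrained. So the quotient given by Theorem \ref{thm:linear} is virtually solvable by Theorem \ref{thm:tits}.
\end{proof}

\section{Homomorphisms to $\Z$}

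Bieri and Strebel \cite{BS} showed that a group of type $FP_2$ which maps onto $\Z$ is an HNN extension of a finitely generated group. We begin by observing that for a finitely supported homomorphism only the ambient group has to be of type $FP_2$. Note that Definition \ref{def:fs} makes sense for any $\Gamma$.

\begin{lemma}\label{lem:tree}
Let $B$ be a finitely generated restrained subgroup of a torsion-free group $\Gamma$ of type $FP_2$. Then every non-zero finitely supported $\varphi:B\to\Z$ is ascending.
\end{lemma}

\begin{proof}
Let $\Delta$ be the $2$-skeleton of a Rips complex of $\Gamma$. It is a connected simplicial complex with vertex set $\Gamma$ on which $\Gamma$ acts freely and cocompactly. As $\Gamma$ is of type $FP_2$, we may choose it with $H_1(\Delta;\Z)=0$. Extend the map $h:\Gamma\to\Z$ of Definition \ref{def:fs} linearly over $\Delta$. It is non-constant on only finitely many $B$-orbits of simplices. So $\Theta=h^{-1}(\frac12+\Z)$ is a locally finite graph on which $B$ acts freely and cocompactly. The stabilizers of its components are therefore finitely generated.

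The components of $\Theta$ are two-sided. They are the edges of a connected graph whose vertices are the components of $\Delta\setminus\Theta$, and this graph is a tree because $H_1(\Delta;\Z)=0$. The function $h$ assigns an integer height to each vertex. Adjacent vertices have consecutive heights, and $b\in B$ shifts heights by $\varphi(b)$. So $B$ acts without inversions, and all elements outside $\ker\varphi$ are hyperbolic.

Since $B$ is restrained, it fixes an end of the tree or preserves a line (\cite{CullerMorgan}, Section 2). In the second case the height tends to $+\infty$ at one end of the line and to $-\infty$ at the other, so both ends are fixed. In either case, translation length towards a fixed end is a homomorphism $B\to\Z$ whose kernel is the set of elliptic elements. This kernel is contained in $\ker\varphi$, and hence equals it. Choose $u$ such that $\varphi(u)$ generates $\varphi(B)$ and $u$ translates towards the fixed end. Let $A$ be the stabilizer of an edge on its axis. Each element of $\ker\varphi$ fixes the ray from any of its fixed points to that end. So $A\subset uAu^{-1}$ and $\ker\varphi=\bigcup_ju^jAu^{-j}$.
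\end{proof}

\begin{prop}\label{prop:nov}
Let $B$ be a finitely generated restrained subgroup of an orientable $PD_3$-group, and let $\varphi:B\to\Z$ be non-zero and finitely supported. Then either $B$ is an ascending HNN extension of a cyclic group, or, after possibly replacing $\varphi$ by $-\varphi$, we have $H_i(B;\Nov_\varphi)=0$ for all $i$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tree} the map $\varphi$ is ascending. Assume that its base $A$ is not cyclic. As $A$ is torsion-free and restrained, it has one end by Stallings' theorem \cite{Stallings}. By Theorem \ref{thm:sikorav} we may assume that $H_0$ and $H_1$ of $B$ with coefficients in $M=\Nov_\varphi$ vanish.

No $b\neq1$ fixes a non-zero element of $M$. Otherwise the support of that element would contain a coset $b_0\langle b\rangle$, on infinitely many members of which $\varphi\leq\varphi(b_0)$. In particular $H^0(A;M)=H^0(B;M)=0$. So $H_3(B;M)=0$, by duality if $B$ has finite index and by \eqref{eq:res} if not.

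The $A$-module $M$ is the increasing union of the modules $\prod_{i\geq j}\Z[\varphi^{-1}(i)]$, which are products of free $\Z A$-modules. Since $A$ is finitely generated, every $1$-cocycle on $A$ takes values in one of them. Since $A$ also has one end, $H^1(A;-)$ vanishes on free modules and hence on their products. Thus $H^1(A;M)=0$, and \eqref{eq:MV} gives $H^1(B;M)=0$. Now Lemma \ref{lem:inj} gives $H_2(B;M)=0$.
\end{proof}

We can now deal with the $PD_3$-group itself. The use of duality to exchange the two Novikov rings is taken from \cite{HK}.

\begin{theorem}\label{thm:closed}
A $PD_3$-group with infinite profinite completion is virtually solvable or contains a non-abelian free group.
\end{theorem}

\begin{proof}
Let $\Gamma$ be such a group and suppose that it is restrained. By Corollary \ref{cor:virt} we may assume that it is orientable and that there is a surjection $\varphi:\Gamma\to\Z$. An HNN extension of a torsion-free cyclic group has cohomological dimension at most $2$. So by Proposition \ref{prop:nov} we may assume that $H_*(\Gamma;\Nov_\varphi)=0$.

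Let $P_*$ be a finite projective resolution of $\Z$ over $\Z\Gamma$. Then $\Nov_\varphi\otimes_{\Z\Gamma}P_*$ is a bounded acyclic complex of projective modules, so it is contractible. Taking its dual, we see that the cohomology of $\Gamma$ with coefficients in $\Nov_\varphi$ vanishes when $\Gamma$ acts by \emph{left} multiplication. Inversion in $\Gamma$ identifies this module with $\Nov_{-\varphi}$ under our usual action. By \eqref{eq:PD} we get $H_1(\Gamma;\Nov_{-\varphi})=0$. Theorems \ref{thm:sikorav} and \ref{thm:fibre} now show that $\ker\varphi$ is a surface group. Being restrained, it is the group of a torus or a Klein bottle. Hence $\Gamma$ is solvable.
\end{proof}

For subgroups of infinite index we use the device by which Jaikin-Zapirain and Linton \cite{JZL} prove homological coherence.

\begin{lemma}\label{lem:fg}
Let $\mA$ be a ring containing $\Z B$ and let $\mR$ be a projective $\Z B$-module. If $\mA\otimes_{\Z B}\mR$ is finitely generated over $\mA$, then $\mR$ is finitely generated.
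\end{lemma}

\begin{proof}
Write $\mR$ as a direct summand of a free module. The elements of $\mA\otimes\mR$ involve only finitely many basis vectors in all. Hence the same is true of the elements of $\mR$, and $\mR$ is a direct summand of a free module of finite rank.
\end{proof}

\begin{prop}\label{prop:chi}
If the subgroup $B$ in Proposition \ref{prop:nov} has infinite index, then it is of type $FP$ and $\chi(B)=0$.
\end{prop}

\begin{proof}
This is clear if $B$ is an ascending HNN extension of a cyclic group. Otherwise we may assume that the complex
\[
0\to\Nov_\varphi\otimes_{\Z B}\mR_B\to\Nov_\varphi^l\to\Nov_\varphi\to0
\]
is exact, and hence split. Its first term is then finitely generated, so $B$ is of type $FP$ by Lemma \ref{lem:fg}. Via $\varphi$ the resolution \eqref{eq:res} gives a complex of free $\Q[x^{\pm1}]$-modules of finite rank. It becomes acyclic over $\Q((x))$, because $\varphi$ extends to a ring homomorphism $\Nov_\varphi\to\Q((x))$. So the alternating sum of the ranks is zero, and setting $x=1$ gives $\chi(B)=0$.
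\end{proof}

\section{The Tits alternative}

\begin{prop}\label{prop:ind}
Let $B$ be a finitely generated restrained subgroup of infinite index in an orientable $PD_3$-group. If the profinite completion of $B$ is infinite, then $B$ maps onto $\Z$.
\end{prop}

\begin{proof}
Suppose that $B$ has finite abelianization. By Corollary \ref{cor:virt} and Proposition \ref{prop:ends}(ii), some subgroup $B'$ of finite index has a non-zero finitely supported homomorphism to $\Z$. By Proposition \ref{prop:chi} it is of type $FP$ and $\chi(B')=0$. As $B$ has finite cohomological dimension, it is also of type $FP$, and $\chi(B)=0$. But by \eqref{eq:res} we have $\chi(B)=1+\dim H_2(B;\Q)>0$.
\end{proof}

\begin{prop}\label{prop:li}
Let $H$ be a finitely generated subgroup of infinite index in an orientable $PD_3$-group. If $H$ is locally indicable and restrained, then it is solvable.
\end{prop}

\begin{proof}
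We may assume that $H\neq1$. By Theorem \ref{thm:field} the ring $\Z H$ lies in a division ring $D$. Let $B\subset H$ be non-trivial and finitely generated. Lemma \ref{lem:inj} embeds the $D$-vector space $H_2(B;D)$ in $H^1(B;D)$, which has finite dimension. Since $H_2(B;D)$ is the kernel of $D\otimes_{\Z B}\mR_B\to D^l$, Lemma \ref{lem:fg} shows that $B$ is of type $FP$.

Choose a surjection $\varphi:H\to\Z$. As $H$ is of type $FP$, we may apply Lemma \ref{lem:tree} with $\Gamma=B=H$. So $\varphi$ is ascending, and its base $A$ is of type $FP$. If $A$ is cyclic, then $\ker\varphi$ is abelian and we are done.

Otherwise $A$ has one end, and we argue as in \cite{BG} and \cite{HillmanT}. We have $H^i(A;\Z H)=0$ for $i\leq1$, and
\[
H^2(A;\Z H)=\bigoplus_{j\in\Z}H^2(A;\Z[\varphi^{-1}(j)])
\]
because $A$ is of type $FP$. The map $\theta$ of \eqref{eq:MV} shifts this grading by one, so $1-\theta$ is injective. Hence $H^i(H;\Z H)=0$ for all $i\leq2$. This is impossible for a group of type $FP$ and cohomological dimension at most $2$ (\cite{Brown}, VIII.6.7).
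\end{proof}

\begin{theorem}\label{thm:main}
Let $H$ be a finitely generated subgroup of a $PD_3$-group. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $H$ is virtually solvable;
\item[(ii)] $H$ contains a non-abelian free group;
\item[(iii)] $H$ contains a non-trivial finitely generated group with no proper subgroup of finite index.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (ii) and (iii) fail. Passing to a subgroup of index at most $2$, we may assume that $H$ lies in an orientable $PD_3$-group $\Gamma$. Every non-trivial finitely generated subgroup $B$ of $H$ has infinite profinite completion. Otherwise $B$, which is infinite, would have a smallest subgroup of finite index, and that subgroup would be as in (iii).

If $H$ has finite index in $\Gamma$, then (i) holds by Theorem \ref{thm:closed}. If the index is infinite, then $H$ is locally indicable by Proposition \ref{prop:ind}, and hence solvable by Proposition \ref{prop:li}.
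\end{proof}

Subgroups of residually finite groups are residually finite, which rules out (iii). We obtain the following.

\begin{corollary}\label{cor:rf}
Every residually finite $PD_3$-group satisfies the Tits alternative. More generally, a finitely generated residually finite subgroup of any $PD_3$-group is virtually solvable or contains a non-abelian free group.
\end{corollary}

\begin{rem}
Hillman asks whether a $PD_3$-group of subexponential growth is virtually nilpotent (\cite{HillmanQ}, Question 27). By Theorem \ref{thm:closed} and the Milnor--Wolf theorem the answer is yes whenever the profinite completion is infinite. By \cite{BB}, Lemma 3.2, the completion of an orientable $PD_3$-group $\Gamma$ is infinite as soon as $\dim H_1(\Gamma;\F_p)\geq2$ for some odd $p$, or $\dim H_1(\Gamma;\F_2)\geq3$.
\end{rem}

\begin{rem}
Our method cannot remove case (iii). Finitely generated linear groups are residually finite, so a group as in (iii) has no non-trivial linear representation. It is not known whether a $PD_3$-group always has a proper subgroup of finite index (\cite{BB}, Conjecture 1.5).
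\end{rem}

\end{document}
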